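\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{{\bf E}}
\newcommand{\Pp}{{\bf P}}
\newcommand{\var}{{\rm var}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\T}{{\cal T}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\Box$\medskip}
\title{Approximate Equilibria with Countably Many States\\ and a Little Chance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We prove that a two-person non-zero-sum stochastic game with countably many states, finitely many moves at each state and bounded Borel payoffs has approximate equilibria if the players cannot give positive probability to any single infinite play. Plays that reach an absorbing state, or any other subgame with approximate equilibria, are exempt from this condition. Consequently every two-person game acquires approximate equilibria once a public coin is tossed infinitely often, or once both players can send one-bit signals. The case of deterministic transitions remains open.

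\medskip\noindent{\bf Key words}: Stochastic Games, Countable State Spaces, Martingales

\section{Introduction}

In a two-person stochastic game the players repeatedly choose moves, simultaneously and with full knowledge of the past, and after each choice chance selects the next state. Each payoff is a bounded Borel function of the infinite play, which covers both limit averages and absorbing payoffs. A pair of strategies is an {\em $\ep$-equilibrium} if neither player gains more than $\ep$ by deviating alone. The game has {\em approximate equilibria} if there is such a pair for every $\ep>0$. Throughout, the state space is countable and each state has finitely many moves.

Zero-sum games of this kind have values (Martin 1998, Maitra and Sudderth 1998). For non-zero-sum games with limit average payoffs, Vrieze and Thuijsman (1989) settled the case of one non-absorbing state and Vieille (2000a, 2000b) that of finitely many. Simon (2011) gave a second proof for the central class, the absorbing positive recursive games, first allowing Player One to send signals and then removing the signals. He explained why his method stops at finitely many states, and he suspected a counter-example beyond them. Flesch and Solan (2023) extended Vieille's theorem to shift-invariant payoffs, again with finitely many states.

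With countably many states, the general results known to us give less than an equilibrium of the game. There is a correlated $\ep$-equilibrium with private signals at every stage (Mashiah-Yaakovi 2015), and some subgame has an $\ep$-equilibrium (Flesch and Solan 2024). Approximate equilibria are known in special classes, notably two-person stopping games (Shmaya and Solan 2004) and stopping games with any number of players and a conditionally atomless filtration (Simon, Solan and Tomkowicz 2026).

\head{Countably many states}\medskip

Call a finite history {\em solvable} if the subgame that starts there has approximate equilibria. Call an infinite play an {\em atom} if the product of its transition probabilities is positive, that is, if some pair of strategies gives it positive probability.

\head{Main Theorem:} {\em If every atom of a two-person stochastic game passes through a solvable history, then the game has approximate equilibria.}\medskip

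In particular, a recursive game with countably many states has approximate equilibria if the transition probabilities between non-absorbing states are bounded away from one. No positivity or absorption property is needed. The theorem also applies to every game in which a public coin is tossed infinitely often, however rarely. It does not give a new proof for finite games with deterministic transitions; there the solvability is supplied by Vieille's theorem.

Finiteness enters Simon's proof in two ways. First, his statistical test tolerates one-stage gains only of order $\ep^3/n$, where $n$ is the number of states, and he shows by example that $n$ cannot be dropped. We tilt the mixed moves slightly, so that the accumulated effect of a player's own randomization follows a martingale driven by chance. The tolerance then depends on $\ep$ alone. Second, he obtains absorption from the pigeon-hole principle. We instead attach to every history a number measuring how far it is from being solvable, start where this number is almost largest, and show that it can be lowered.

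Several ideas are borrowed. Jump functions and the martingale test are as in Simon (2011). The division into cases according to who holds a good exit goes back to Vrieze and Thuijsman and to Vieille. Public lotteries over rarely used exits appear in Solan and Solan (2020), and Simon, Solan and Tomkowicz (2026) drew such lotteries from an atomless filtration. Step 3 of Section 5 adapts the treatment of solvable subgames by Flesch and Solan. Our tilting is a relative of the balancing walks of Alweiss, Liu and Sawhney (2021) and Liu, Sah and Sawhney (2022).

\head{Organization}\medskip

Section 2 contains the model and two probabilistic lemmas. Section 3 introduces plans and proves Theorem 1, that a cheap plan yields an approximate equilibrium. Section 4 studies a reply correspondence for a single stage. Section 5 proves Theorem 2, that cheap plans exist. Section 6 gives the consequences for noise and signals, and Section 7 describes what remains open.

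\section{Preliminaries}

\subsection{The Model}

Let $S$ be the countable set of states. At $s\in S$ the players have finite non-empty sets of moves $A^s_1$ and $A^s_2$, and $p(t|s;a,b)$ is the transition probability to $t$. A {\em history} is a sequence $h=(s_0,a_0,b_0,\dots,s_n)$ whose transitions all have positive probability. Its length is $n$, and $h'$ denotes a one-stage extension, or {\em successor}, of $h$. A {\em play} is an infinite sequence of this kind, and $h_n$ is its truncation of length $n$. The payoffs $f_1,f_2$ are Borel functions on the Polish space of plays, rescaled to take values in $[0,1]$. A strategy assigns a mixed move to every history.

Given mixed moves $x=(x_1,x_2)$ at $h$, a move is {\em used} if it has positive probability. We write $\E[\,\cdot\,|a]$ for the expectation over $h'$ when the owner of the move $a$ plays it and the opponent follows $x$. For vectors in ${\bf R}^2$, inequalities and maxima are taken by coordinates, $|\cdot|$ is the Euclidean norm, and the subscript $i$ is the coordinate of Player $i$.

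We use Doob's inequality, L\'evy's zero-one law and the conditional Borel--Cantelli lemma (Williams 1991). The last says that adapted variables in $[0,1]$ and their one-step conditional expectations almost surely have finite sums together.

Fix a sufficiently small $\ep>0$ and put
$$\delta=\ep^3,\qquad \theta=\ep^3/4,\qquad \beta=\ep^{10},\qquad \gamma=\ep^{12},\qquad \kappa=\ep^{28}.$$
All constants in the notation $O(\cdot)$ are absolute.

\subsection{Values}

We quote one result about zero-sum games. For every history $h$, the zero-sum subgame with payoff $f_i$ to Player $i$ has a value $v_i(h)$ (Martin 1998, Maitra and Sudderth 1998). Moreover Player $i$ has a single strategy $x_i^*$ that guarantees $v_i(h)-\kappa$ in the subgame at $h$, for all $h$ at once (Mashiah-Yaakovi 2015; see Flesch and Solan 2024, Sections 2 and 4.1). To {\em punish} means that each player holds the other to at most $v_i(h)+\kappa$.

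Let $D_i(h)$ be the exact amount that $x^*_i$ guarantees at $h$. Then, for every move $b$ of the opponent,
\begin{equation}\label{D}
v_i(h)-\kappa\le D_i(h)\le v_i(h),\qquad D_i(h)\le \E[D_i(h')\,|\,x_i^*(h),b].
\end{equation}

\head{Lemma 2.1:} Suppose that at every history $h$ the mixed move of Player $i$ is within $r(h)$ of $x^*_i(h)$ in total variation. Then $f_i\ge\limsup_n D_i(h_n)$ almost surely on the event $\sum_n r(h_n)<\infty$.

\head{Proof:} If the player follows $x_i^*$ from some history on, then eventually $\E[f_i|h_n]\ge D_i(h_n)$, and the inequality holds almost surely by L\'evy's law. Suppose that under the given strategies it fails with positive probability on the stated event. By L\'evy's law there is a history $h$ given which, with probability at least $3/4$, the inequality fails and the remaining terms $r(h_n)$ sum to at most $1/4$. From $h$, couple this play with the one in which $x^*_i$ is followed. The probability that they separate while the partial sum is at most $1/4$ is at most $1/4$. So the inequality fails under $x^*_i$ with probability at least $1/2$, a contradiction. \done

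\subsection{Chance}

For each $(s,a,b)$ fix a set of states whose probability $\pi$ satisfies
$$\pi(1-\pi)\ge \tfrac15\big(1-\max_t p(t|s;a,b)\big).$$
If some state has probability at least $1/3$, take a most likely state. Otherwise collect states until their total first reaches $1/3$. Let $\xi$ be the indicator that the next state lies in this set, minus $\pi$. Then $|\xi|\le1$, and {\em whatever moves are chosen} $\xi$ has mean zero and variance $\pi(1-\pi)$.

\head{Lemma 2.2:} Under any strategies, almost surely either the play is an atom or $\sum_n\pi_n(1-\pi_n)=\sum_n\xi_n^2=\infty$.

\head{Proof:} By conditional Borel--Cantelli the two sums are almost surely finite together. If they are finite, so is $\sum_n(1-\max_tp(t|s_n;a_n,b_n))$. By the same lemma, almost surely all but finitely many transitions then go to a most likely state. Hence the product of the transition probabilities is positive. \done

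\section{From Plans to Equilibria}

\subsection{Plans}

Given mixed moves $x$ at $h$ and a function $V$ from the successors of $h$ to $[0,1]^2$, put
$$\bar V=\E V(h'),\qquad \var=\E|V(h')-\bar V|^2,\qquad \Delta^i(a)=\E[V(h')|a]-\bar V,$$
where $a$ is a move of Player $i$. The {\em load} of a pair of moves is
$$\lambda(a,b)=\var+|\Delta^1(a)|^2+|\Delta^2(b)|^2.$$
By orthogonality $\E|\Delta^1|^2+\E|\Delta^2|^2\le\var$, so $\E\lambda\le2\,\var$.

A {\em plan} at a history, its {\em root}, prescribes mixed moves up to a bounded stopping time. The histories it reaches with positive probability are its {\em nodes}. Those where it stops are {\em leaves}, and the others are {\em inner}. Every node carries a {\em promise} $V(h)\in[0,1]^2$, and every inner node is labelled {\em loose} or {\em tight}. The root carries a {\em debt} $d\in[0,3\beta^2]$, which evolves by
$$d(h')=\begin{cases}(1-\xi^2)\big(d(h)+\min(\lambda,\beta^2)\big)&\text{if $h$ is loose,}\\ (1-\xi^2)\,d(h)&\text{if $h$ is tight.}\end{cases}$$
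We require two conditions.

\begin{itemize}
\item[(P1)] At every node $v_i(h)\le V_i(h)+\ep$. At every inner node $\E[v_i(h')|a]\le V_i(h)+\ep$ for every move $a$ of Player $i$.
\item[(P2)] At a loose node $d(h)\le2\beta^2$, and $|\Delta^i_i(a)|\le\gamma$ for every used move $a$ of Player $i$.
\end{itemize}
Thus the debt never exceeds $3\beta^2$. At loose nodes, small departures from indifference are free. The debt records how much randomization at such nodes chance has not yet had time to imitate.

The {\em running cost} of an inner node is $|\bar V-V(h)|$, to which at a tight node we add $\sum_i\sum_ax_i(a)\Delta^i_i(a)^2$. The {\em terminal cost} of a leaf is $\tau(h,V(h))$. Here $\tau(h,z)\le1$ is the infimum of the $r\geq0$ for which some pair of strategies in the subgame at $h$ gives each Player $i$ at least $z_i-r$, and allows no deviation worth more than $z_i+r$. The {\em cost} of a plan is the expected sum of its running and terminal costs.

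Let $c(h,d,z)$ be the infimum of the costs of plans at $h$ with initial debt $d$ and initial promise $z$. It is non-decreasing in $d$. For $z\ge D(h)$ it is at most $\tau(h,z)$, since a plan may stop at once. Define
$$\Phi(h,d,z)=c(h,d,z)+\theta|z|^2.$$

\head{Lemma 3.1:} Let a plan at $h$ have initial debt $d$, initial promise $z$ and expected total running cost $K$. Let $\hat h$ be the leaf that it reaches. Then $|\E V(\hat h)-z|\le K$, the expected sum of $\var$ over the inner nodes is at most $2+3K$, and
$$\Phi(h,d,z)\le\E\,\Phi\big(\hat h,d(\hat h),V(\hat h)\big)+2K-\theta\,\E|V(\hat h)-z|^2.$$

\head{Proof:} The first claim follows by summing $\bar V-V$ over the inner nodes. The second follows by summing
$$\E|V(h')|^2=\var+|\bar V|^2\ge\var+|V(h)|^2-3|\bar V-V(h)|.$$
Attaching nearly optimal plans at finitely many leaves of probability close to one gives $c(h,d,z)\le K+\E\,c(\hat h,d(\hat h),V(\hat h))$. Finally, the first claim gives $\E|V(\hat h)|^2\ge|z|^2+\E|V(\hat h)-z|^2-3K$, and $3\theta\le1$. \done

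\subsection{Tracking}

Fix a plan. For each player we define the {\em tracked effect} $F^i(a)\in{\bf R}^2$ of a used move. At a tight node $F^i=0$. At a loose node let $U$ be the set of used moves with $|\Delta^i(a)|\le\beta$, and let $\mu$ be the conditional mean of $\Delta^i$ on $U$ (zero if $U$ is empty). Put $F^i=\Delta^i-\mu$ on $U$ and $F^i=0$ off $U$. Then
\begin{equation}\label{F}
\E F^i=0,\qquad \E|F^i|^2\le\var,\qquad x_i(U^c)\le\var/\beta^2,\qquad |F^i|^2\le4\min(\lambda,\beta^2).
\end{equation}
For the last inequality, note that $|F^i|\le2\beta$ and $|\mu|^2\le2\,\var$. The bound on $\mu$ follows from Jensen's inequality if $x_i(U)\ge1/2$, and from $\var\ge\beta^2/2$ otherwise.

Each player has a {\em tracker} $Y\in{\bf R}^2$ and a positive semi-definite matrix $B$, with $B=0$ at the root. We omit the superscript $i$. If the player's move has tracked effect $F$, then
\begin{equation}\label{Y}
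\tilde B=B+FF^T,\qquad B'=(1-\xi^2)\tilde B,\qquad Y'=Y+F+\xi\tilde B^{1/2}\eta.
\end{equation}
The initial tracker and the vectors $\eta\in\{-1,1\}^2$, one for each player and stage, are parameters to be chosen later. By (\ref{F}) and induction $\tr B\le4d$. So along every path of the plan
\begin{equation}\label{B}
\tr\tilde B\le12\beta^2,\qquad |Y'-Y|\le7\beta,\qquad \sum_n\xi_n^2\,\tr\tilde B_n\le\sum_n|F_n|^2.
\end{equation}

Let $\varphi$ be the probability density on ${\bf R}^2$ proportional to $\exp(-\sqrt{1+|y|^2/\delta^2})$. Its derivatives of order $k\le5$ are $O(\delta^{-k}\varphi)$, and $\varphi(y+y')\le e^{|y'|/\delta}\varphi(y)$. Put
$$\varphi_B=\varphi-\tfrac12\tr(B\nabla^2\varphi).$$
For $\tr B\le12\beta^2$ this is a probability density between $\varphi/2$ and $2\varphi$, and its derivatives of order $k\le3$ are $O(\delta^{-k}\varphi)$. The {\em tilted} mixed move is
$$\tilde x_i(a)=x_i(a)\big(1+\langle F(a),\nabla\log\varphi_B(Y)\rangle\big).$$
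It is a probability distribution because $\E F=0$, and
\begin{equation}\label{tilt}
|\tilde x_i(a)/x_i(a)-1|=O(|F(a)|/\delta)\le\ep .
\end{equation}

\head{Lemma 3.2:} Let $Y$ have density $\varphi_B$, let the move $a$ be drawn from $\tilde x_i$, and let $\eta$ be uniform and independent of both. Then $a$ has distribution $x_i$. Given $a$, and for any fixed value of $\xi$, the density of $Y'$ is within $O\big(\ep(|F|^2+\xi^2\tr\tilde B)\big)$ of $\varphi_{B'}$ in $L^1$.

\head{Proof:} Write $\partial$ for the derivative along $F=F(a)$. The joint density of $(a,Y)$ is $x_i(a)(\varphi_B+\partial\varphi_B)$, whose integral is $x_i(a)$. By Taylor's formula, the density of $Y+F$ given $a$ is
$$(\varphi_B+\partial\varphi_B)(\cdot-F)=\varphi_B-\tfrac12\partial^2\varphi_B+O(|F|^3\delta^{-3})\varphi=\varphi_{\tilde B}+O(\beta\delta^{-3}|F|^2)\varphi.$$
The vector $\xi\tilde B^{1/2}\eta$ is symmetric with covariance $\xi^2\tilde B$. Adding it does not increase $L^1$ distances, and it turns $\varphi_{\tilde B}$ into
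$$\varphi_{\tilde B}+\tfrac12\xi^2\tr(\tilde B\nabla^2\varphi_{\tilde B})+O(\beta\delta^{-3}\xi^2\tr\tilde B)\varphi=\varphi_{B'}+O(\beta\delta^{-3}\xi^2\tr\tilde B)\varphi .$$
Since $\beta\delta^{-3}=\ep$, the lemma follows. \done

\subsection{First Main Theorem}

\head{Theorem 1:} If there is a plan at $h$ of cost at most $\ep^3$, then the subgame at $h$ has an $O(\ep)$-equilibrium.

\head{Proof:} Let $z$ be the initial promise. Fix values for the parameters, so that the trackers are functions of the history. At an inner node define, for a used move of Player $i$,
$$\zeta^i=\E\big[V_i(h')-V_i(h)-F^1_i-F^2_i\ \big|\ \text{the move of Player }i\big],$$
with the opponent playing the tilted mixed move. Let $G^i$ be the running sum of $\zeta^i$.

The players use the tilted moves, subject to three tests.
\begin{itemize}
\item At every node, $|Y^1|\le\ep$ and $|Y^2|\le\ep$.
\item Every move is one used by the plan, and leaves its owner with $G^i\le\ep$.
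\item At the leaf, $\tau(\hat h,V(\hat h))<\ep$.
\end{itemize}
After a failed test they punish. At a leaf that passes, they use strategies witnessing $\tau<\ep$.

\head{No deviation of Player $i$ is worth more than $z_i+10\ep$.} This is clear from (P1) if a test fails at the root. Otherwise stop at the first node where the plan ends, or punishment begins, or the deviator selects a move that will fail the test. By (P1) and (\ref{tilt}) the expected payoff from there is at most $V_i+3\ep$.

Up to that node, $V_i-G^i-Y^1_i-Y^2_i$ is a martingale. Indeed, by (\ref{Y}) and the definition of $\zeta^i$, its increments have mean zero given the deviator's move, because $\xi$ has mean zero given both moves. At that node $G^i\le\ep$, not counting the move selected there, and each tracker has moved by at most $3\ep$. So the expectation of $V_i$ there is at most $z_i+7\ep$, which proves the claim.

\head{The tests are usually passed.} Now choose the parameters independently at random, the initial trackers with density $\varphi$ and each $\eta$ uniformly. We compare the play with an {\em ideal process}, which follows the tilted moves to a leaf without any tests. In it, after each stage each tracker is redrawn with the least probability needed to make its conditional density exactly $\varphi_{B'}$. Call a redrawing a {\em correction}.

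The following hold in the ideal process, by Lemma 3.2 and induction. Given the history, the pasts of the two trackers are independent and the present tracker $Y^i$ has density $\varphi_{B^i}$. The history itself has the distribution prescribed by the plan. (Independence is preserved because each move depends only on its owner's tracker, and chance depends only on the moves.) The real and ideal processes agree until the first correction or failed test. So it is enough to bound the probability of these events in the ideal process.

By Lemma 3.1, (\ref{F}) and (\ref{B}), the expected sums of $\var$, $|F|^2$ and $\xi^2\tr\tilde B$ are $O(1)$. Hence by Lemma 3.2 a correction occurs with probability $O(\ep)$. The test at the leaf fails with probability at most $\ep^2$.

For a tracker, let $Z=Y'-Y$ be its step before any correction. Let $\nu$ be $\var$ plus the expectation of $\xi^2\tr\tilde B$ under the plan, so $\nu$ depends on the node alone. Given the past, (\ref{F}) and (\ref{tilt}) show that $|\E Z|=O(\nu/\delta)$ and $\E|Z|^2=O(\nu)$. As $|Z|\le\delta$,
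$$\E|Y+Z|^4-|Y|^4\le O\big(|Y|^3/\delta+|Y|^2+\delta^2\big)\nu .$$
Given the node, $Y$ has density at most $2\varphi$, so the right side has mean $O(\delta^2\nu)$. Sum this until the first correction or the first time that $|Y|>\ep$. The probability that the latter comes first is $O(\delta^2/\ep^4)=O(\ep^2)$.

It remains to bound $G^i$, say for $i=1$. Put
$$I(a,b)=\E[V(h')|a,b]-\bar V-\Delta^1(a)-\Delta^2(b).$$
This has mean zero in each argument under $x$, and mean square at most $\var$. The function $\Delta^2-F^2$ has mean zero under $x_2$. It also has mean zero under $\tilde x_2$, since it is constant on the set $U$ and $\tilde x_2=x_2$ off $U$. Therefore
$$\zeta^1=\big(\bar V_1-V_1(h)\big)+\big(\Delta^1_1-F^1_1\big)(a)+\sum_b(\tilde x_2-x_2)(b)\,I_1(a,b).$$
We treat the three terms in turn.
\begin{itemize}
\item The absolute values of the first terms have expected sum at most $\ep^3$.
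\item The second terms are martingale differences. At a tight node their variance is part of the running cost. At a loose node they equal $\mu_1$ on $U$, are bounded by $\gamma$, and satisfy $x_1(U)|\mu_1|\le\gamma x_1(U^c)$. So their variance there is at most $2\gamma^2x_1(U^c)\le2\ep^4\var$. The total variance is $O(\ep^3)$.
\item The third terms are martingale differences for the filtration generated by the history and the tracker of Player Two, given which $a$ has distribution $x_1$. By (\ref{tilt}) their total variance is $O(\beta^2/\delta^2)$.
\end{itemize}
By the inequalities of Markov and Doob, $G^1$ exceeds $\ep$ with probability $O(\ep)$.

Thus, averaged over the parameters, Player $i$ receives at least $\E V_i(\hat h)-O(\ep)\ge z_i-O(\ep)$. For each value of the parameters, the gain of Player $i$ from deviating is at most the non-negative difference between $z_i+10\ep$ and that player's payoff. The sum of these two differences has mean $O(\ep)$. So it is $O(\ep)$ for some value of the parameters. \done

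\section{The Waiting Correspondence}

Fix a history $h$, mixed moves $x$, and a function $u$ from the successors of $h$ to $[0,1]^2$. For a move $a$ of Player $i$ put
$$z=\E u(h'),\quad e(a)=\E[u(h')|a],\quad j_i(a)=\E[D_i(h')|a],\quad J_i=\max_aj_i(a).$$
Here $J_i$ is the {\em jump} value. By (\ref{D}), $J_i\ge\sum_ax_i^*(a)j_i(a)\ge D_i(h)$.

The {\em score} of the move $a$ is
$$g_i(a)=j_i(a)+\psi(e_i(a)-z_i),\qquad\text{where }\ \psi(t)=\frac4\gamma\,{\rm sign}(t)\Big(|t|-\frac\gamma2\Big)^+ .$$
Note that $\psi$ is non-decreasing and that $|\psi(t)|\le2$ exactly when $|t|\le\gamma$. Let $g_i^*$ be the highest score. Let $\chi_i(a)$ be $1$ if $g_i(a)\ge g^*_i-\kappa$, be $0$ if $g_i(a)\le g_i^*-2\kappa$, and be linear in the score in between. Put
$$r_i=\sum_ax^*_i(a)(1-\chi_i(a)).$$

A {\em waiting reply} of Player $i$ is a mixed move $\chi_ix_i^*+r_iy$, where $y$ is a distribution on the moves of highest score. So the player keeps to $x^*_i$, except that moves of low score are replaced. A {\em best reply} is a distribution on the moves that maximize $e_i$. Both correspondences have non-empty convex values, and closed graphs in $(x,u)$ for pointwise convergence. In the two lemmas below we assume $u\ge D$, so that $e_i\ge j_i$.

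\head{Lemma 4.1:} Let each $x_i$ be a convex combination of a waiting reply and a best reply. Then $z\ge D(h)$. Every move $a$ of Player $i$ has $e_i(a)\le z_i+\gamma$, and every used move has $e_i(a)\ge z_i-\gamma$. In particular $J_i\le z_i+\gamma$.

\head{Proof:} A move that maximizes $e_i$ has $e_i\ge z_i$, so $g^*_i\ge0$. A move used by a waiting reply has score at least $g_i^*-2\kappa$, so its $\psi$ is at least $-2$. This proves the lower bound for used moves.

Some used move has $e_i\le z_i$. If it maximizes $e_i$, the upper bound is clear. Otherwise it is used by a waiting reply and has score at most $1$. Then $g_i^*\le2$, and so $\psi\le2$ for all moves.

Let $a^*$ maximize $j_i$ and let $a$ have the highest score. The value of $\psi$ at $a$ is at least its value at $a^*$. If they are equal then $j_i(a)=J_i$, and if not then $e_i(a)>e_i(a^*)\ge J_i$. In either case $e_i(a)\ge J_i$. So the mean of $e_i$ under a waiting reply is at least $\sum_ax^*_i(a)j_i(a)\ge D_i(h)$. The same bound holds for a best reply. Hence $z_i\ge D_i(h)$. \done

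Call a move of Player $i$ an {\em exit} if $e_i(a)<z_i-\gamma/2$, that is, if its $\psi$ is negative. Let $\ell_i$ be the largest value of $e_i$ among the exits, or $-\infty$ if there are none. Put
$$\bar D_i=\E D_i(h'),\qquad q_i=\sum_ax_i(a)\,\psi(e_i(a)-z_i)^+.$$
Both $q_i$ and the total probability of the exits are $O(\var/\gamma^2)$, where $\var$ is computed from $u$.

\head{Lemma 4.2:} Let $x_i$ be a waiting reply. Then
\begin{itemize}
\item[(a)] $J_i\le\max(\ell_i,\ \bar D_i+q_i+2\kappa)$;
\item[(b)] if $\ell_i\le D_i(h)-\kappa$, then $\bar D_i+q_i\ge D_i(h)+\kappa r_i$;
\item[(c)] $\E[u_i(h')|b]\ge D_i(h)-r_i$ for every move $b$ of the opponent.
\end{itemize}

\head{Proof:} If the maximizer $a^*$ of $j_i$ is an exit, then $J_i\le\ell_i$. Otherwise $g_i^*\ge J_i$, and every used move has $j_i+\psi^+\ge J_i-2\kappa$. This proves (a).

Under the assumption of (b), $a^*$ is not an exit, so $g^*_i\ge D_i(h)$. Every move with $\chi_i(a)<1$ has $j_i(a)\le g_i^*-\kappa$. For an exit this follows from $j_i(a)\le\ell_i$, and for any other move from $j_i(a)\le g_i(a)$. Therefore
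$$\bar D_i+q_i\ge\sum_ax_i^*(a)\big(\chi_i(a)j_i(a)+(1-\chi_i(a))g_i^*\big)\ge D_i(h)+\kappa r_i.$$

Part (c) follows from (\ref{D}), because $x_i$ is within $r_i$ of $x_i^*$ in total variation. \done

\section{Second Main Theorem}

\head{Theorem 2:} If every atom passes through a solvable history, then at every initial state there is a plan of cost at most $\ep^3$.\medskip

As $\ep$ is arbitrarily small, Theorems 1 and 2 give the Main Theorem.

\head{Proof:} Call a history {\em live} if none of its proper truncations is solvable. Initial states are live. Define
$$m(h)=\inf\{\Phi(h,3\beta^2,z)\ |\ D(h)\le z\le(1,1)\},\qquad m^*=\sup_{h\text{ live}}m(h).$$
It suffices to show $m^*\le3\theta$. Suppose that $m^*>3\theta$, and let $\T$ be the set of live histories with $m(h)>m^*-\kappa$.

If $h$ is solvable, a cluster point $z$ of its approximate equilibrium payoffs has $z\ge D(h)$ and $\tau(h,z)=0$, so $m(h)\le2\theta$. Hence no member of $\T$ is solvable, and the successors of members of $\T$ are live. We shall find a member of $\T$ at which $m\le m^*-\kappa$.

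\head{Step 1; construct a waiting play that stays in $\T$.}\medskip

Choose a live $h^0$ with $m(h^0)>m^*-\kappa/4$. Let $\T_0$ consist of $h^0$ and those extensions of it that stay in $\T$ from $h^0$ on. For every live $h$ choose $u^0(h)\ge D(h)$ with
$$\Phi(h,3\beta^2,u^0(h))\le m(h)+\kappa/4.$$

Fix a horizon $N$, and call the members of $\T_0$ of length less than $N$ {\em early}. Given mixed moves $x(h)$ at all early histories, define $u$ backwards: $u(h)=\E u(h')$ if $h$ is early, and $u=u^0$ at the other successors of early histories. Compute the loads from $u$, for all pairs of moves, and define a {\em gauge} forwards by
$$\hat d(h^0)=3\beta^2,\qquad \hat d(h')=(1-\xi^2)\min\big(\hat d(h)+\lambda,\ 3\beta^2\big).$$
Both $u$ and $\hat d$ are continuous in $x$ for the product topology.

At an early history allow the waiting replies if $\hat d<\beta^2$, the best replies if $\hat d>\beta^2$, and convex combinations of the two if $\hat d=\beta^2$. This correspondence on a countable product of simplices has closed graph and non-empty convex values. By the Kakutani--Fan--Glicksberg theorem it has a fixed point $x^N$, with associated $u^N$ and $\hat d^N$. Lemma 4.1 and backward induction give $u^N\ge D$.

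Start at any early $h$ with a debt $d\le\min(\hat d^N(h)+\beta^2,3\beta^2)$. Follow $x^N$ while the history is early, promise $u^N$, and call a node loose exactly when $\hat d^N\le\beta^2$. The two recursions preserve the inequality $d\le\hat d^N+\beta^2$. So (P2) holds by Lemma 4.1. So does (P1), even with $\gamma+\kappa$ in place of $\ep$. At tight nodes the players use best replies, and hence the running cost is zero.

At the leaves of this plan $\Phi\le m^*+\kappa/4$, and at leaves outside $\T$ even $\Phi\le m^*-3\kappa/4$. Lemma 3.1 at $h^0$, with debt $3\beta^2$, gives
$$m^*-\kappa/4<m^*+\kappa/4-\kappa\,\Pp^N(\text{the play leaves $\T$ by stage $N$}).$$
So this probability is less than $1/2$.

Pass to a sequence of horizons along which $x^N$, $u^N$ and $\hat d^N$ converge pointwise, to $x$, $u$ and $\hat d$. On $\T_0$ we have $u(h)=\E u(h')$, the recursion for $\hat d$, and the conclusions of Lemma 4.1. Wherever $\hat d<\beta^2$, both players use waiting replies. For large $N$ the plan above remains a plan if its initial promise is changed to $u(h)$, and its running cost is then $|u(h)-u^N(h)|$. So by Lemma 3.1,
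\begin{equation}\label{top}
\Phi(h,\beta^2,u(h))\le m^*+\kappa/4
\end{equation}
for all $h\in\T_0$. The same holds at their successors outside $\T$, where $u=u^0$.

Put $x=x^*$ outside $\T_0$, and let $\Pp$ be the distribution of the play from $h^0$ under $x$. Let $\Omega$ be the event that the play stays in $\T_0$ forever. Probabilities of events of finite horizon pass to the limit, so $\Pp(\Omega)\ge1/2$.

While the play is in $\T_0$, $u(h_n)$ is a bounded martingale. So the sums of $\var$, $\lambda$ and $q_i$ over those stages have finite expectation, and on $\Omega$ the vector $u(h_n)$ converges almost surely to some $w$. A play in $\Omega$ meets no solvable history, so by assumption it is not an atom. By Lemma 2.2, almost surely on $\Omega$,
\begin{equation}\label{noise}
\sum_n\pi_n(1-\pi_n)=\sum_n\xi_n^2=\infty .
\end{equation}
Since $\hat d(h_{n+1})\le(1-\xi_n^2)(\hat d(h_n)+\lambda_n)$ and $\sum\lambda_n<\infty$, the gauge tends to zero. Thus, almost surely on $\Omega$, both players eventually use only waiting replies.

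\head{Step 2; divide the players into active and passive.}\medskip

On $\Omega$ put
$$L_i=\limsup_n\ell_i(h_n),\qquad M_i=\limsup_nD_i(h_n).$$
Call Player $i$ {\em passive} on a play if $M_i>L_i+\kappa$, and {\em active} otherwise.

Fix a stage $k$ and a rational number $\rho$. Stop at the first $n\ge k$ at which $h_n\notin\T_0$, or $\hat d\ge\beta^2$, or $\ell_i>\rho-\kappa$. From stage $k$ until then, Lemma 4.2(b) shows that $X_n=\max(D_i(h_n),\rho)$ satisfies
$$\E[X_{n+1}|h_n]\ge X_n-q_i(h_n)+\kappa\,r_i(h_n){\bf 1}\{D_i(h_n)\ge\rho\}.$$
As $X$ is bounded and $\sum q_i$ is integrable, almost surely the stopped sequence converges and the last terms are summable. On a passive play take $\rho$ between $L_i+\kappa$ and $M_i$, and take $k$ so large that the stop never occurs. We obtain, almost surely on $\Omega$,
\begin{equation}\label{passive}
\text{if $i$ is passive, then }\ D_i(h_n)\to M_i\ \text{ and }\ \sum r_i(h_n)<\infty .
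\end{equation}

For each $k$ and $n\geq k$ we have $\bar D_i(h_n)\le\E[\sup_{l\ge k}D_i(h_l)\,|\,h_n]$. So L\'evy's law gives $\limsup\bar D_i(h_n)\le M_i$. Since $q_i\to0$, Lemma 4.2(a) yields, almost surely on $\Omega$,
\begin{equation}\label{jump}
\limsup_nJ_i(h_n)\le\begin{cases}M_i+2\kappa&\text{if $i$ is passive,}\\ L_i+3\kappa&\text{if $i$ is active.}\end{cases}
\end{equation}

\head{Step 3; show that the players are not both passive.}\medskip

Suppose that with positive probability the play is in $\Omega$ and both players are passive. On this event $f_i\ge M_i$ almost surely, by (\ref{passive}) and Lemma 2.1. (In that lemma take $r=1$ at the members of $\T_0$ where $\hat d\geq\beta^2$.) By (\ref{jump}) there is then a $z\in[0,1]^2$ such that, with positive probability, the play is in $\Omega$, $|f_i-z_i|\le\kappa$, and eventually $J_i\le z_i+4\kappa$, for both $i$.

By L\'evy's law and inner regularity, there are $h^1\in\T_0$ and a closed set $Q$ of plays through $h^1$ with $\Pp(Q|h^1)\ge1-\kappa^2$, on which these properties hold, the bound on $J_i$ from $h^1$ on. The truncations of plays in $Q$ form a tree. Since $Q$ is closed, its infinite branches are exactly the plays in $Q$.

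Let $H^i$ be the running sum, starting at $h^1$, of the conditional probabilities of leaving the tree at the next stage, given the move of Player $i$. The players follow $x$ until the play leaves the tree or some $H^i$ exceeds $\kappa$, and then they punish. If both comply, the expected total of $H^i$ is at most $\kappa^2$. So punishment has probability at most $3\kappa$, and Player $i$ receives at least $z_i-4\kappa$.

Now let Player $i$ deviate. A move that takes $H^i$ above $\kappa$ is worth at most $J_i+2\kappa\le z_i+6\kappa$. The same bound holds for a punishment that starts inside the tree. The probability of leaving the tree while $H^i\le\kappa$ is at most $\kappa$. A play that is never punished lies in $Q$. So no deviation is worth more than $z_i+7\kappa$.

As $D_i(h^1)\le J_i(h^1)\le z_i+4\kappa$, we get $\tau(h^1,\max(z,D(h^1)))\le8\kappa$. Hence $m(h^1)\le8\kappa+2\theta<m^*-\kappa$, which contradicts $h^1\in\T$.

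\head{Step 4; find a combination of exits acceptable to both players.}\medskip

A {\em target} consists of a non-empty set ${\cal I}\subseteq\{1,2\}$, vectors $w$, $z$ and $e^j$ $(j\in {\cal I})$ in $[0,1]^2$, and weights $\alpha_0\ge0$ and $\alpha_j>0$ $(j\in {\cal I})$ summing to one, such that
$$z=\alpha_0w+\sum_{j\in {\cal I}}\alpha_je^j,\qquad e^j_j=z_j\ \text{ for }j\in {\cal I},\qquad |z-w|\ge\gamma/2 .$$

By Step 3, on almost every play in $\Omega$ some player is active. We attach a target to such a play, with $w=\lim u(h_n)$. An active Player $j$ has infinitely many exits along the play. By compactness, a subsequence of their values $e(a)$ converges to a vector $e^j$ with $e^j_j=L_j$. By the definition of an exit, $L_j\le w_j-\gamma/2$. There are three cases.

\begin{itemize}
\item Player $j$ is active and the opponent $i$ is passive. Then $e^j_i\ge M_i$ by Lemma 4.2(c) and (\ref{passive}). Take ${\cal I}=\{j\}$ and $z=e^j$, with $\alpha_j=1$.
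\item Both are active, and $e^j_i\ge L_i$ for some $j$ with opponent $i$. Again take ${\cal I}=\{j\}$ and $z=e^j$, with $\alpha_j=1$.
\item Both are active, $e^1_2<L_2$ and $e^2_1<L_1$. Take ${\cal I}=\{1,2\}$ and $z=(L_1,L_2)$. Then $e^1$ lies directly below $z$, $e^2$ lies directly to its left, and $w$ exceeds $z$ in both coordinates. The weights are given by
$$\alpha_0:\alpha_1:\alpha_2=1:\frac{w_2-L_2}{L_2-e^1_2}:\frac{w_1-L_1}{L_1-e^2_1}.$$
\end{itemize}
In all cases (\ref{jump}) gives $\limsup J_i(h_n)\le z_i+3\kappa$ for both players.

Given a target, call $h\in\T_0$ {\em regular} if $|u(h)-w|\le\kappa$, if $J_i(h)\le z_i+4\kappa$ for both $i$, and if every exit at $h$ has probability at most $\kappa\min_{j\in {\cal I}}\alpha_j$. Call a regular history an {\em opportunity} for $j\in {\cal I}$ if Player $j$ has an exit there with $|e(a)-e^j|\le\kappa$, and designate one such exit.

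Along almost every play in $\Omega$ the probability of the exits tends to zero, because $\var\to0$. So, for its own target and for all nearby targets with the same ${\cal I}$, the play is eventually regular and has infinitely many opportunities for each $j\in {\cal I}$. A countable set of targets is dense, so one fixed target has this property with positive probability. Fix it.

By L\'evy's law there is a regular history $h^1$ given which, with probability at least $1-\kappa$, the play is {\em good}. This means that it is regular from $h^1$ on, has infinitely many opportunities for each $j\in {\cal I}$, and satisfies (\ref{noise}).

\head{Step 5; turn the target into a plan that lowers $m(h^1)$.}\medskip

We describe a plan at $h^1$ with initial debt $3\beta^2$ and only tight nodes. Unless stated otherwise the players use $x$.

The plan uses {\em lotteries} run by chance. A lottery has a parameter $t\in[0,1]$. After each stage $t$ is replaced by $t+\sigma\xi$, where $\sigma\ge0$ depends on the state and the moves and is the largest number keeping both possible results in $[0,1]$. (If $\pi$ is $0$ or $1$, then $t$ is unchanged.) The lottery ends when $t\in\{0,1\}$, which happens at each stage with conditional probability at least $\pi(1-\pi)$. If it ends at $1$ the plan stops; call this a {\em cash-out}. If it ends at $0$ a new round begins. Whatever moves are chosen, $t$ is a martingale.

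The plan first waits until the debt is at most $\beta^2$. It then runs a lottery from $t=1/2$. The rounds are as follows, where $\alpha_j=0$ for $j\notin {\cal I}$ and
$$\rho_1=\kappa\alpha_1,\qquad \rho_2=\frac{\kappa\alpha_2}{1-\kappa\alpha_1},\qquad t_0=\frac{\kappa\alpha_0}{1-\kappa\alpha_1-\kappa\alpha_2}.$$
For each $j\in {\cal I}$ in turn, wait for an opportunity for $j$. There Player $j$ plays the designated exit with probability $\rho_j$, and otherwise follows $x_j$ conditioned on the other moves. If that exit is played, the plan stops at the next history. If no designated exit is played, the round ends with a lottery from $t_0$.

The plan also stops on reaching a history that is not regular, and at a horizon $N$. Call these last two kinds of stop {\em failures}, unless they follow a designated exit.

\medskip{\em Failures are rare.} By regularity, $\rho_j$ is at least the probability that $x_j$ gives to the designated exit. So the other moves have no more probability than under $x$. Hence any history reached without a designated exit is at most as likely as under $\Pp(\cdot|h^1)$.

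Without the horizon, therefore, the probability of failing, or of running forever along a play that is not good, is at most $\kappa$. Running forever along a good play has probability zero. Indeed, on a good play the debt tends to zero and every wait ends, every lottery ends almost surely by (\ref{noise}), and each round stops the plan with probability bounded away from zero. So for large $N$ the probability of a failure is at most $2\kappa$.

\medskip{\em The promises.} We first define a {\em nominal} promise. It is $(z+w)/2$ during the initial wait, and $z+t(w-z)$ during a lottery. During a round it is the conditional expectation of the round's outcome, counted as $e^j$ for an exit of Player $j$, as $w$ for a cash-out, and as $z$ for a new round. These outcomes have probabilities $\kappa\alpha_j$, $\kappa\alpha_0$ and $1-\kappa$, so at the start of a round the nominal promise is $z$.

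The nominal promise is a martingale and, until the plan stops, stays within $O(\kappa)$ of the segment from $z$ to $w$. At an opportunity where the exit may be played it is within $O(\kappa)$ of $z$, and it changes by $O(\rho_j)$ if the exit is not played.

The actual promise $V$ is the nominal one at inner nodes and is $u$ at the leaves. The only exception is the root, where it is
$$z^0=\max\big((z+w)/2,\ D(h^1)\big).$$
At a regular history $D_i\le J_i\le z_i+4\kappa$ and $D_i\le u_i\le w_i+\kappa$, so $|z^0-(z+w)/2|=O(\kappa)$. There we also have $J_i\le w_i+\gamma+\kappa$ by Lemma 4.1. The mixed moves differ from $x$ by $O(\kappa)$, and $u\ge D$ at the leaves. So (P1) follows from (\ref{D}).

\medskip{\em The running cost is $O(\kappa)$.} At a leaf, the difference between the actual and nominal promises has norm at most $\kappa$ after a cash-out, and at most $2$ after a failure. After a designated exit, its conditional mean has norm at most $\kappa$. So the terms $|\bar V-V|$ have expected sum $O(\kappa)$.

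For the other part of the running cost, let $P_e$, $P_c$ and $P_f$ be the conditional probabilities at a node that the next stage brings a designated exit, a cash-out or a failure. Their expected sums over the plan are at most $1$, $1$ and $2\kappa$. Compare $\E[V_i(h')|a]$ with the nominal promise to Player $i$ at the node. If $a$ is the designated exit, they differ by $O(\kappa)$, because $e^i_i=z_i$. For any other used move they differ by at most
$$O(P_e)+\kappa P_c(a)+P_f(a),$$
where the last two probabilities are conditioned on $a$. A variance is at most the mean square distance from any constant, and $P_e\le2\kappa$. Hence
$$\sum_ax_i(a)\Delta^i_i(a)^2=O(\kappa P_e+\kappa P_c+P_f),$$
with $x_i$ here the mixed move of the plan. The expected sum of these terms is $O(\kappa)$.

\medskip{\em The gain.} The first lottery ends in a cash-out, without failure, with probability at least $1/2-2\kappa$. In that case $|V(\hat h)-z^0|\ge\gamma/4-O(\kappa)\ge\gamma/5$. So $\E|V(\hat h)-z^0|^2\ge\gamma^2/60$.

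At a leaf that is not a failure the debt is at most $\beta^2$, so (\ref{top}) applies. At a failure $\Phi\le2$. Lemma 3.1 now gives
$$m(h^1)\le\Phi(h^1,3\beta^2,z^0)\le m^*+O(\kappa)-\theta\gamma^2/60 .$$
Since $\kappa=4\ep\,\theta\gamma^2$, the right side is less than $m^*-\kappa$ for small $\ep$. This contradicts $h^1\in\T$. \hfill q.e.d.

\section{Signaling}

Call a state {\em absorbing} if it is never left and each player has only one move there. A history that ends in such a state is solvable.

\head{Corollary 6.1:} If the transition probabilities between non-absorbing states are bounded away from one, then the game has approximate equilibria.

\head{Proof:} Along an atom the transition probabilities tend to one. So every atom reaches an absorbing state. \done

\head{Corollary 6.2:} Every two-person stochastic game has approximate equilibria once a public fair coin is tossed at each stage of some infinite set of stages.

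\head{Proof:} Include the stage and the last toss in the state. The resulting game has no atoms. \done

Say that {\em both players can signal} at a state if each move of each player comes in two copies, labelled $0$ and $1$, and neither the transitions nor the payoffs depend on the labels.

\head{Corollary 6.3:} Suppose that every atom either reaches an absorbing state or makes infinitely many visits to states where both players can signal. Then the game has approximate equilibria.

\head{Proof:} Form a second game by deleting the labels and announcing a fair coin toss after each visit to such a state. All its atoms are absorbed, so it has an $\ep$-equilibrium. In the original game let each player follow this equilibrium, choose labels uniformly and independently, and read the sum of the two labels modulo $2$ as the coin. This is the jointly controlled lottery of Aumann and Maschler (1995).

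Whatever one player does, the sum is a fair coin independent of the moves and the transition. The deviator learns nothing from the labels beyond this sum. So every deviation in the original game is a deviation in the second game, with the deviator's own labels serving as private randomization. \done

The Main Theorem also combines with the known results for finitely many states. With shift-invariant payoffs, for example, it is enough that every atom enters a state from which only finitely many states can be reached (Flesch and Solan 2023).

\section{Games Without Chance}

One would like to know that {\em every} two-person stochastic game with countably many states has approximate equilibria. We have neither proved nor disproved this. The Main Theorem shows that a counter-example must contain an atom all of whose truncations are themselves counter-examples, and that it would be destroyed by an occasional public coin. Simon (2011) proposed to look for one among random walks on lattices. By Corollary 6.1 this cannot succeed if chance contributes a fixed amount of randomness to every step. Walks driven only by the players' own moves are not excluded.

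Our proof uses chance three times: to drive the trackers, to run the first lottery of Step 5, and to realize the weight $\alpha_0$ in the third case of Step 4. The last use seems the hardest to remove. In that case both players prefer $w$ to $z$, so neither can be trusted to run the lottery alone. This is why we need signals from both players, whereas with finitely many states Simon needed them only from Player One, and in the end not at all.

\section{References}
\begin{description}
\item[Alweiss, R., Liu, Y.P. and Sawhney, M. (2021).] ``Discrepancy Minimization via a Self-Balancing Walk'', {\em Proceedings of STOC 2021}; arXiv:2006.14009.
\item[Aumann, R.J. and Maschler, M. (1995).] {\em Repeated Games with Incomplete Information}, MIT Press.
\item[Flesch, J. and Solan, E. (2023).] ``Equilibrium in Two-Player Stochastic Games with Shift-Invariant Payoffs'', {\em J. Math. Pures Appl.}, {\bf 179}; arXiv:2203.14492.
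\item[Flesch, J. and Solan, E. (2024).] ``Stochastic Games with General Payoff Functions'', {\em Math. Oper. Res.}, {\bf 49}; arXiv:2208.12096.
\item[Liu, Y.P., Sah, A. and Sawhney, M. (2022).] ``A Gaussian Fixed Point Random Walk'', {\em Proceedings of ITCS 2022}; arXiv:2104.07009.
\item[Maitra, A. and Sudderth, W. (1998).] ``Finitely Additive Stochastic Games with Borel Measurable Payoffs'', {\em Int. J. Game Th.}, {\bf 27}, pp. 257-267.
\item[Martin, D. (1998).] ``The Determinacy of Blackwell Games'', {\em J. Symbolic Logic}, {\bf 63}, pp. 1565-1581.
\item[Mashiah-Yaakovi, A. (2015).] ``Correlated Equilibria in Stochastic Games with Borel Measurable Payoffs'', {\em Dynamic Games and Applications}, {\bf 5}, pp. 120-135.
\item[Shmaya, E. and Solan, E. (2004).] ``Two-Player Nonzero-Sum Stopping Games in Discrete Time'', {\em Ann. Probab.}, {\bf 32}, pp. 2733-2764.
\item[Simon, R.S. (2011).] ``A Proof of the Vieille Result Using a Kind of Discount Factor'', arXiv:1110.2454.
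\item[Simon, R.S., Solan, E. and Tomkowicz, G. (2026).] ``Multiplayer Stopping Games with a Conditionally Atomless Filtration'', arXiv:2611.07184.
\item[Solan, E. and Solan, O.N. (2020).] ``Quitting Games and Linear Complementarity Problems'', {\em Math. Oper. Res.}, {\bf 45}, pp. 434-454.
\item[Vieille, N. (2000a).] ``Two-Player Stochastic Games I: A Reduction'', {\em Israel J. Math.}, {\bf 119}, pp. 55-91.
\item[Vieille, N. (2000b).] ``Two-Player Stochastic Games II: The Case of Recursive Games'', {\em Israel J. Math.}, {\bf 119}, pp. 93-126.
\item[Vrieze, O.J. and Thuijsman, F. (1989).] ``On Equilibria in Repeated Games with Absorbing States'', {\em Int. J. Game Th.}, {\bf 18}, pp. 293-310.
\item[Williams, D. (1991).] {\em Probability with Martingales}, Cambridge University Press.
\end{description}

\end{document}
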